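# When can resampling be trusted in high dimension?

Claude

*Autonomous unpublished manuscript*

## Abstract

El Karoui and Purdom showed that the bootstrap and the jackknife misjudge the variability of regression estimators when $p/n$ does not tend to zero, and they doubted that a universal remedy exists. We determine the scope of black-box resampling for arbitrary statistics. We assume only that no single observation matters in the limit. There is no model, and no smoothness, moment or normality condition.

We prove that the values of such a statistic on overlapping subsamples converge, along subsequences, to a function of independent Gaussian fields and an independent noise. This leads to a dichotomy. If the subsampling histogram settles to a nonrandom shape, however wrong, then it differs from the sampling law by exactly one Gaussian convolution factor. A single explicit procedure restores that factor, even when the sampling law is not normal. If the histogram does not settle, no black-box method can be consistent for the corresponding limit and for its contiguous alternatives.

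As an application, the procedure gives asymptotically exact confidence intervals for $L_1$, quantile and Huber regression with $p$ proportional to $n$, under unknown elliptical designs and heteroskedastic errors without moments.

## 1 Introduction

Resampling promises to assess an estimator by recomputing it, with no theory specific to that estimator. El Karoui and Purdom (2016) found that the standard methods break this promise in linear regression when $p/n\to\kappa\in(0,1)$. The residual bootstrap undercovers, while the pairs bootstrap and the jackknife overcover. Their corrections mostly required knowledge of the design distribution, and their jackknife correction failed for $L_1$ loss. Their larger concern was with estimators too complicated to analyze, for which resampling is the only tool available. We address that concern directly.

**The setting.** We treat the estimator as a black box and evaluate it on subsamples of size $m=\lfloor\pi n\rfloor$, for a fixed $\pi\in(0,1)$. The fraction $\pi$ may be as close to 1 as desired, so subsampling need not change the aspect ratio appreciably. Both the estimator and the data distribution may vary arbitrarily with $n$.

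**What counts as success.** We ask for the sampling law of the estimator at size $m$, up to location. We also ask for a confidence interval for its median. In the regression model of Section 4.1, that median is asymptotically the true contrast $v'\beta$.

### 1.1 Organization and main results of the paper

In Section 2 we find the form that the limit of the subsample values must take (Theorem 1).

In Section 3 we prove the main result, Theorem 2. It says that three properties are equivalent: the histogram stabilizes, the limit is a Gaussian plus an independent noise, and the sampling law is estimable by a black-box method. We then construct one method that works in all these cases (Theorem 3).

In Section 4 we verify the condition for nonsmooth regression estimators. We treat every contrast under elliptical designs (Theorem 4), and almost every contrast of a penalized estimator under general designs (Theorem 5). Proofs are in the appendix.

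### 1.2 Background: when resampling works

Politis and Romano (1994) showed that subsampling is consistent for essentially any statistic with a limit law, provided $m/n\to0$. That regime is unavailable when $p$ is proportional to $n$. For fixed $m/n$, Wu (1990) treated means and approximately linear statistics.

Mammen (1992) characterized bootstrap consistency for linear statistics. Beran (1997) did so in locally asymptotically normal parametric models, through equivariance and a convolution structure. Theorem 2 is in their spirit, but needs neither linearity nor a model. Impossibility results for unstable estimators appear in Leeb and Pötscher (2006) and Austern and Syrgkanis (2020). Cavaliere, Fanelli and Georgiev (2025) use random bootstrap limits as a diagnostic.

The role of higher Hoeffding components in the bias of the jackknife goes back to Efron and Stein (1981); see also Bousquet and Houdré (2019). Extrapolating across resampling schemes goes back at least to Bickel and Yahav (1988).

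### 1.3 Background: high-dimensional regression and Gaussian approximation

In the proportional regime, Cattaneo, Jansson and Newey (2018) give standard errors for least squares. Lei, Bickel and El Karoui (2016) and Louart (2026) prove central limit theorems for smooth M-estimators. Clarté et al. (2024) compute the limits of several resampling schemes under Gaussian designs. Bellec and Koriyama (2024) characterize and estimate the overlap of subsample fits for Gaussian designs and twice differentiable losses. Liang and Ma (2026) obtain bootstrap variance consistency for least squares from a learned generative model, under score approximation assumptions. Each of these results concerns a specific class of estimators.

Our proof of Theorem 1 uses the invariance principle of Mossel, O'Donnell and Oleszkiewicz (2010). It also uses the fact that Gaussian polynomials of bounded degree decompose into asymptotically normal building blocks. This is due to Herry, Malicet and Poly (2024), and Jones (2026) gives an ultralimit formulation close to the first two steps of our Lemma 3. We include a proof because we need correlated inputs and unbounded degrees.

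The separation into noise-stable and noise-sensitive parts comes from Benjamini, Kalai and Schramm (1999) and Tsirelson (2004). Theorem 1 also resembles the representations of exchangeable arrays in Kallenberg (2005).

### 1.4 Notation and conventions

For each $n$, let $Z_1,Z_2,\dots$ be i.i.d. with law $P_n$ on any measurable space. Only the first $n$ are observed. Let $\hat\theta$ be a symmetric measurable real function of $m$ observations. For an $m$-set $S\subset\mathbb N$, put
$$T(S)=a_n\big(\hat\theta(Z_i:i\in S)-\theta_n\big).$$
The rate $a_n$ is known and the centering $\theta_n$ is not. We assume that the laws $J_n$ of $T(S)$ are tight, and call this setup a *problem*. The index $n$ may run along a subsequence.

The *histogram* $L_n$ is the law of $T(S)$ given the data, for $S$ uniform among the $m$-subsets of $[n]$. It is observable up to translation. We compare laws by
$$d(\mu,\mu')=\inf_x d_{BL}\big(\mu,\mu'(\cdot-x)\big),$$
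where $d_{BL}$ is the bounded Lipschitz metric. This distance is weakly continuous, and it vanishes exactly when the two laws are translates.

A problem has *negligible influence* if
$$\max_{i\le m}\big|T([m])-T\big(([m]\setminus\{i\})\cup\{m+i\}\big)\big|\to0\quad\text{in probability.}\tag{N}$$

## 2 What subsampling sees

Consider sequences of $m$-sets $S_1,\dots,S_r$, with $r$ fixed. Call them *admissible*, with overlap matrix $R$, if $|S_a\cap S_b|/m\to R_{ab}$ and each set keeps a private part:
$$\liminf_n \Big|S_a\setminus\bigcup_{b\ne a}S_b\Big|\Big/m>0 .$$
Then $R$ is positive definite. Independent uniform subsamples are admissible in probability, with $R_{ab}=\pi$ for $a\ne b$.

Given positive integers $k_1,k_2,\dots$, let $G^1,\dots,G^r$ be jointly Gaussian centered sequences with
$$\operatorname{Cov}(G^a_j,G^b_{j'})=R_{ab}^{\,k_j}\,1_{j=j'}.$$
Let $U^1,\dots,U^r$ be independent standard normal variables, independent of the $G^a$. A problem has *resampling limit* $(f,k)$, where $f:\mathbb R^{\mathbb N}\times\mathbb R\to\mathbb R$ is measurable, if for every admissible family
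$$\big(T(S_a)\big)_{a\le r}\Rightarrow\big(f(G^a,U^a)\big)_{a\le r}.\tag1$$

**Theorem 1.** *Under (N), every subsequence has a further subsequence along which the problem has a resampling limit.*

**Interpretation.** The field $G_j$ behaves like an asymptotically normal degenerate U-statistic of order $k_j$. The variable $U$ is the part of the statistic that is renewed by replacing any positive fraction of the data. Classical delta-method asymptotics involve only order one. High dimension brings in the other orders and the noise $U$, and Theorem 1 says that nothing else can appear.

**Consequence for the histogram.** Let $J$ be the law of $f(G,U)$. Put $\Lambda=\operatorname{diag}(\pi^{k_j/2})$, and let $\xi,\zeta$ be independent standard Gaussian sequences. Applying (1) to independent subsamples gives the joint moments of the integrals $\int g\,dL_n$. Hence, as random measures,
$$L_n\Rightarrow L_\xi:=\text{law of } f\big(\Lambda\xi+(I-\Lambda^2)^{1/2}\zeta,\,U\big)\text{ given }\xi.\tag2$$

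## 3 Which sampling laws can be estimated

### 3.1 The dichotomy

We need three definitions.

The histogram *stabilizes* if $d(L_n,L_n^0)\to0$ in probability for some nonrandom laws $L_n^0$. These laws need not be close to $J_n$.

A resampling limit is *additive* if, for some $c\in\ell^2$, the variable $f(G,U)-\langle c,G\rangle$ is independent of $G$. We then write $\nu$ for its law and put
$$C(t)=\sum_jc_j^2\,t^{k_j}.$$

A *black-box method* is a sequence of maps, possibly randomized, from the *table* $\big(a_n\hat\theta(S):S\subset[n],\,|S|=m\big)$ to probability laws. Its computing time is unlimited. It is *consistent* if the distance $d$ from its output to $J_n$ tends to zero in probability. A resampling limit is *estimable* if one method is consistent for every problem satisfying (N) whose table is contiguous to the table of a problem with that limit. Allowing contiguous alternatives excludes methods that merely guess the right answer at one point.

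**Theorem 2.** *For a problem with resampling limit $(f,k)$, the following are equivalent.*

1. *The histogram stabilizes.*
2. *The limit is additive.*
3. *The limit is estimable.*

*If they fail, there is a statistic and there are data laws $P_n,P_n'$ with the following properties. Both problems satisfy (N), and the first has limit $(f,k)$. Their tables are mutually contiguous, yet their sampling laws converge to limits that are not translates of one another.*

**Implications.** In the additive case, (2) reads
$$J=\nu*\mathcal N\big(0,C(1)\big),\qquad L_\xi=\nu*\mathcal N\big(Y,\,C(1)-C(\pi)\big),\tag3$$
where $Y=\langle c,\Lambda\xi\rangle\sim\mathcal N(0,C(\pi))$. So a stable histogram lacks exactly one Gaussian factor, of variance $C(\pi)$. It is consistent without correction if and only if $c=0$.

**Examples.** These are illustrations and are not used in the proofs.

- A sample mean has $C(t)=\sigma^2t$. Here (3) is the usual finite population correction.
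- For least squares with standard Gaussian design and $p/m\to\kappa<1$, the statistic $\sqrt p(\hat\beta_1-\beta_1)$ has $C(t)=\sigma_\epsilon^2\kappa t/(1-\kappa t)$; compare LeJeune, Javadi and Baraniuk (2020). All orders contribute. The ratio $C'(1)/C(1)=1/(1-\kappa)$ is the jackknife inflation factor of El Karoui and Purdom.
- The normalized maximum of $n$ independent Gaussian sample means has $c=0$ and $\nu$ Gumbel. Adding a further independent mean gives an estimable law that is neither normal nor Gumbel.
- A mean soft-thresholded on the $n^{-1/2}$ scale, near the threshold, is not additive.

Some condition like (N) is needed. Suppose the statistic counts the observations of a type that has probability $1/m$. With probability bounded away from zero, the data look as if that type did not exist. No method is then consistent in both situations.

### 3.2 A corrected histogram

The missing variance $C(\pi)$ measures the difference between disjoint and overlapping samples. We cannot observe disjoint subsamples when $\pi>1/2$. However, $C$ is a power series with nonnegative coefficients and $C(0)=0$, so its increments above $\pi$ determine it.

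Put $t_0=\pi$ and $t_l=\pi+(1-\pi)/(l+1)$ for $l\ge1$. Fix any integers $D_n\to\infty$.

1. For $0\le l\le D_n$, let $\hat h_l(u)$ be the average of $\cos\big(u[T(S)-T(S')]\big)$ over pairs of $m$-subsets of $[n]$ with $|S\cap S'|=\lceil t_lm\rceil$.
2. Let $\hat u$ be the largest $u\le1$ such that $\hat h_0\ge1/2$ on $[0,u]$. Put
$$\hat\Delta_l=\hat u^{-2}\log\frac{\max\{\hat h_l(\hat u),\hat h_0(\hat u)\}}{\hat h_0(\hat u)}.$$
3. Among the polynomials $\hat C(t)=\sum_{k=1}^{D_n}w_kt^k$ with all $w_k\ge0$, take a minimizer of
$$\sum_{l=1}^{D_n}2^{-l}\big(\hat\Delta_l-\hat C(t_l)+\hat C(\pi)\big)^2 .$$
4. Return $\hat J_n=L_n*\mathcal N(0,\hat C(\pi))$.

Any number of Monte Carlo subsamples tending to infinity may replace the full averages.

Let $\bar\theta_n$ be a median of $\hat J_n$ expressed in the units of $\hat\theta$, which is observable. Define
$$I_n=\bar\theta_n\pm z_{1-\alpha/2}\,\hat C(\pi)^{1/2}/a_n .$$

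**Theorem 3.** *Suppose the problem has an additive resampling limit. Then $\hat C(\pi)\to C(\pi)$ and $d(\hat J_n,J_n)\to0$ in probability. If moreover $c\ne0$ and $J$ has median zero, then*
$$a_n(\bar\theta_n-\theta_n)\Rightarrow\mathcal N(0,C(\pi)),\qquad \mathbb P(\theta_n\in I_n)\to1-\alpha .$$

Arguing along subsequences, Theorems 1–3 give the following statement.

**Corollary.** *For any statistic with negligible influence, if the histogram stabilizes, then $\hat J_n$ is consistent.*

**Implications for confidence intervals.** We have $C(\pi)\le\pi C(1)$, and every interval of $J$-probability $1-\alpha$ has length at least $2z_{1-\alpha/2}C(1)^{1/2}$. So $I_n$ is asymptotically at most $\sqrt\pi$ times as long as the oracle interval based on one subsample and the true law $J$. Its center is asymptotically normal even when the estimator is not.

## 4 Regression with nonsmooth losses

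### 4.1 Unpenalized regression with elliptical design

Let $y_i=X_i'\beta+\epsilon_i$ and $X_i=\lambda_i\Sigma^{1/2}\Gamma_i$, where $\Gamma_i\sim\mathcal N(0,I_p)$ and $\Sigma$ is positive definite. The pairs $(\epsilon_i,\lambda_i)$ are i.i.d. from a fixed law and are independent of the $\Gamma_i$. Within a pair, any dependence is allowed.

Let $\hat\beta(S)$ minimize $\sum_{i\in S}\rho(y_i-X_i'b)$. If the minimizer is not unique, take the centroid of the set of minimizers.

**Theorem 4.** *Let $\rho$ be convex and Lipschitz, with unique minimizer 0. Assume that $\epsilon_i$ has no atoms, $\lambda_i\ne0$ almost surely, and $\mathbb E\lambda_i^4<\infty$. Let $p/n\to\kappa\in(0,1)$ and take $\pi\in(\kappa,1)$. Let $v$ be any deterministic contrast with $v'\Sigma^{-1}v$ bounded away from 0 and $\infty$.*

*Apply the procedure to $\hat\theta=v'\hat\beta$ with $a_n=\sqrt p$. Then $\hat J_n$ is consistent, $I_n$ has length $O_P(n^{-1/2})$, and*
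$$\mathbb P(v'\beta\in I_n)\to1-\alpha .$$

This covers the $L_1$, quantile and Huber losses, and allows Cauchy errors. The procedure uses no information about $\rho$, $\Sigma$, the $\lambda_i$ or the error law.

### 4.2 Going beyond elliptical designs

Now let $(y_i,X_i)$ be i.i.d., with no model for $y_i$ and any dependence among the coordinates of $X_i$. Define
$$\hat\beta(S)=\arg\min_b\ \frac1m\sum_{i\in S}\ell(y_i,X_i'b)+\operatorname{pen}(b)+\frac\tau2\|b\|^2 .\tag4$$
Here $\ell(y,\cdot)$ is convex and 1-Lipschitz, $\operatorname{pen}$ is any finite convex function minimized at 0, and $\tau>0$ is fixed. Examples include support vector machines and elastic-net quantile regression.

**Theorem 5.** *Suppose that $p\to\infty$, $\|\mathbb EX_1X_1'\|_{op}=O(1)$ and $\mathbb E\|X_1\|^4=O(n^2)$. There are sets $\mathcal V_n$ of unit vectors, with uniform measure tending to 1, such that the following holds for every choice of $v\in\mathcal V_n$. The estimate $\hat J_n$ is consistent for the law of $\sqrt p\,v'(\hat\beta-\mathbb E\hat\beta)$.*

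## 5 Conclusion

The failure of the standard methods in high dimension does not rule out universal resampling. For statistics with negligible influence, a histogram with a nonrandom shape can always be repaired, and always by the same procedure. A shape that remains random is an obstruction for every black-box method.

The results have limits. They are asymptotic: we give no rates and no numerical study, and the extrapolation may need large samples. Resampling here measures variability and does not remove bias. Theorem 5 covers most contrasts, not every prescribed one.

Finally, $\hat J_n$ targets sample size $\lfloor\pi n\rfloor$. Suppose it is consistent for each $\pi$ near 1, and that the limiting distance $d$ to the full-sample law vanishes as $\pi\to1$. Then letting $\pi\to1$ slowly enough estimates the full-sample law. We do not give a rule for that rate.

---

# Appendix

## S1 The resampling limit (proof of Theorem 1)

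### S1.1 Reduction to countably many expectations

Let $\bar{\mathbb R}=[-\infty,\infty]$, and let $\mathcal C$ be the unit ball of $C(\bar{\mathbb R})$. For $g\in\mathcal C$ and $|W|\le m$, put
$$M_g(W)=\mathbb E\big[g(T(S))\mid Z_i,\ i\in W\big],$$
where $S$ is any $m$-set containing $W$.

Given sets $W_1,\dots,W_r$, the *cell* $I\subset[r]$ consists of the indices that lie in $W_a$ exactly for $a\in I$. A cell is *shared* if $|I|\ge2$.

**Lemma 1.** *Consider two families of $r$ sets of size at most $m$. Suppose each set has at most $(1-\delta)m$ indices in shared cells, and the sizes of corresponding shared cells differ by at most $\varepsilon m$ in total. Then the two values of $\mathbb E\prod_aM_{g_a}(W_a)$ differ by at most $2r\sqrt{\varepsilon/\delta}$.*

*Proof.* Let $V_j$ be the variance of the order-$j$ Hoeffding component of $g(T)$. Then
$$\operatorname{Var}M_g([k])=\sum_jV_j\binom kj\Big/\binom mj .$$
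This is convex in $k$ and at most 1. So for $k\le l\le m$ with $k<m$,
$$\|M_g([l])-M_g([k])\|_2^2\le\frac{l-k}{m-k}.$$
Private indices can be integrated out without changing the expectation. Do so, and then shrink each shared cell to the smaller of its two sizes. Each factor moves by at most $\sqrt{\varepsilon/\delta}$ in $L^2$, and the two resulting expectations are equal. ∎

A *test* consists of an integer $r$, functions $g_1,\dots,g_r$ from a fixed countable dense subset of $\mathcal C$, and rationals $\alpha_I\ge0$ with
$$\sum_{I\ni a}\alpha_I=1,\qquad \alpha_{\{a\}}>0\quad\text{for all }a.$$
Its overlap matrix is $R_{ab}=\sum_{I\ni a,b}\alpha_I$. Its value $\Psi_n$ is $\mathbb E\prod_ag_a(T(S_a))$ for $m$-sets whose shared cells have sizes $\lfloor\alpha_Im\rfloor$. There are countably many tests.

To prove (1), it suffices to show that for every test
$$\Psi_n\to\mathbb E\prod_ag_a\big(f(G^a,U^a)\big).\tag{S1}$$
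Indeed, along subsequences the cell proportions of an admissible family converge, and Lemma 1 lets us approximate them by rationals. The right side of (S1) is continuous in $R$. To see this, approximate $f$ in probability by continuous functions of finitely many coordinates.

Pass to a subsequence along which every test has a limit $\Psi$.

### S1.2 Transfer to Gaussian space

For a Markov kernel $K$, write $Kg(x)=\int g(y)K(x,dy)$.

**Lemma 2.** *Assume (N). For each $\ell$ there are an integer $q\ge\ell$ and a kernel $K_\ell$ from a Euclidean space to $\bar{\mathbb R}$ such that, for each of the first $\ell$ tests,*
$$\Big|\Psi-\mathbb E\prod_aK_\ell g_a(X^a)\Big|\le1/\ell .$$
*Here the $X^a$ are jointly Gaussian standard vectors with cross-covariances $\frac{R_{ab}-1/q}{1-1/q}\,I$.*

*Proof.* We choose parameters $D,s,q,\Delta,n$ in that order, making each error as small as required.

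*Step 1: discretization.* Take a continuous partition of unity $\phi=(\phi_1,\dots,\phi_D)$ on $\bar{\mathbb R}$ and points $y_1,\dots,y_D$ such that each $g_a$ is uniformly close to $\langle\mathbf g_a,\phi\rangle$. Here $\mathbf g_a=(g_a(y_i))_{i\le D}$.

Put $M(W)=(M_{\phi_i}(W))_{i\le D}$, with the convention $M(W)=M(\emptyset)$ if $|W|>m$. This vector lies in the probability simplex.

*Step 2: sampling from a large pool.* Take a pool $Z=(Z_1,\dots,Z_{qm})$ with $q\ge r$. Independently for each index, assign it to cell $I\neq\emptyset$ with probability $\alpha_I/q$, and otherwise to no set. This defines sets $B_1,\dots,B_r$, each a Bernoulli$(1/q)$ sample of the pool.

Obtain $W_a$ from $B_a$ by keeping each element independently with probability $s<1$, independently over $a$. Let
$$\Xi=\mathbb E\Big[\prod_a\langle\mathbf g_a,M(W_a)\rangle\,\Big|\,Z\Big].$$
The cell sizes of $(W_a)$, divided by $m$, converge in probability. Their limits do not depend on $q$, and they tend to $\alpha_I$ as $s\to1$. Also $\mathbb P(|W_a|>m)\to0$. By Lemma 1, $\mathbb E\Xi$ is close to $\Psi$ for $s$ near 1 and $n$ large.

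Next we show that $\operatorname{Var}\Xi\le r/q$. For fixed $W=(W_a)$, let $H_{W,A}$ be the Hoeffding component of the product on a nonempty set $A$ of indices. It vanishes unless $A\subset\bigcup_aW_a$, an event of probability at most $r/q$. By Cauchy–Schwarz,
$$\|\mathbb E_WH_{W,A}\|_2^2\le(r/q)\,\mathbb E_W\|H_{W,A}\|_2^2 .$$
Summing over $A$ gives the claim. So for $q$ large, with probability at least $3/4$, the variable $\Xi$ is close to $\Psi$ for all $\ell$ tests.

*Step 3: low degree and low influence.* Fix $Z$. For a Bernoulli$(s/q)$ set $W$, expand $M(W)$ in products of the standardized inclusion indicators, with vector coefficients $c_A$. Then $\sum_A\|c_A\|^2\le1$, and
$$\omega:=\max_i\sum_{A\ni i}\|c_A\|^2\le\mathbb E_W\max_{i\in W}\|M(W)-M(W\setminus\{i\})\|^2 .$$
For $|W|\le m$, each difference on the right is a conditional expectation of the change in $\phi(T)$ when observation $i$ is replaced. Jensen's inequality and (N) therefore give $\mathbb E\omega\to0$.

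Let $x_i^a$ be the standardized indicator of the event $i\in B_a$. Then $\mathbb E[M(W_a)\mid Z,B_a]=F(x^a)$, where
$$F(x)=\sum_A\eta^{|A|}c_A\prod_{i\in A}x_i,\qquad \eta^2=\frac{s(1-1/q)}{1-s/q}\le s .$$
The thinnings are independent, so $\Xi=\mathbb E_B\prod_a\langle\mathbf g_a,F(x^a)\rangle$.

Let $Q$ be the truncation of $F$ to degree at most $\Delta$, and let $\operatorname{pr}$ be the Euclidean projection onto the simplex. Replacing $F$ by $\operatorname{pr}Q$ changes $\Xi$ by at most $r\sqrt D\,s^{\Delta/2}$.

*Step 4: invariance.* The function $(z_a)_a\mapsto\prod_a\langle\mathbf g_a,\operatorname{pr}z_a\rangle$ is bounded and Lipschitz. Approximate it uniformly by a function with bounded third derivatives.

Replace the vectors $(x_i^a)_{a\le r}$, one index $i$ at a time, by Gaussian vectors with the same covariance. That covariance is the one in the statement. Since $Q$ is affine in each coordinate, Taylor's formula bounds the $i$th error by a constant times $\sum_a\mathbb E\|\partial_iQ\|^3$, evaluated at the hybrid inputs.

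We use hypercontractivity (Mossel, O'Donnell and Oleszkiewicz, 2010): for multilinear polynomials of bounded degree in independent standardized variables with bounded fourth moments, the $L^3$ norm is at most a constant times the $L^2$ norm. The total error is thus at most a constant times
$$\sum_i\Big(\sum_{A\ni i,\ |A|\le\Delta}\|c_A\|^2\Big)^{3/2}\le\Delta\sqrt\omega .$$
The constant does not depend on $n$ or $Z$.

For $n$ large, choose one realization of $Z$ for which $\omega$ is small and the conclusion of Step 2 holds. Set $K_\ell(x,\cdot)=\sum_i(\operatorname{pr}Q(x))_i\,\delta_{y_i}$. ∎

### S1.3 Compactness in Gaussian space

We use three standard facts about Wiener chaos (Nourdin and Peccati, 2012, Chapters 2, 5 and 6).

- On a sum of finitely many chaoses, all $L^p$ norms with $2\le p<\infty$ are equivalent, with constants independent of the dimension.
- (Nualart–Peccati.) Multiple integrals $I_k(h_\ell)$ with convergent variance are asymptotically normal if $\|h_\ell\otimes_jh_\ell\|\to0$ for all $0<j<k$.
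- (Peccati–Tudor.) A vector of multiple integrals of fixed orders with convergent covariance is asymptotically jointly normal if each coordinate is asymptotically normal.

Fix a free ultrafilter $\mathcal U$. The last two facts also hold along $\mathcal U$, by extracting subsequences. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^{\mathbb N}$.

**Lemma 3.** *Let $K_\ell$ be kernels from Euclidean spaces to $\bar{\mathbb R}$. There are orders $k_j$ and a kernel $K$ from $\mathbb R^{\mathbb N}$ to $\bar{\mathbb R}$ with the following property. Whenever correlation matrices $R_\ell$ converge to a positive definite $R$,*
$$\lim_{\mathcal U}\mathbb E\prod_aK_\ell g_a(X^a)=\mathbb E\prod_aKg_a(G^a)\qquad\text{for all }g_a\in\mathcal C .$$
*Here the $X^a$ are jointly Gaussian standard vectors with cross-covariances $(R_\ell)_{ab}I$.*

*Proof.* Let $\mathcal H$ be the Hilbert ultraproduct of the Gaussian $L^2$ spaces. Its elements are bounded sequences $(F_\ell)$, modulo null sequences, with inner product $\lim_{\mathcal U}\mathbb EF_\ell F'_\ell$. Let $\mathcal H_k$ consist of the sequences in the $k$th chaos, and let $\Pi_k$ be the projection onto it. Multiplication is continuous from $\mathcal H_{\le j}\times\mathcal H_{\le k}$ to $\mathcal H_{\le j+k}$.

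*Step 1: generators.* Call $F\in\mathcal H_k$, $k\ge1$, *primitive* if it is orthogonal to all products $F'F''$ with $F'\in\mathcal H_j$, $F''\in\mathcal H_{k-j}$ and $0<j<k$.

Every element of $\mathcal H_k$ is a primitive plus a limit of sums of terms $\Pi_k(F'F'')$. Also $F'F''-\Pi_k(F'F'')$ lies in $\mathcal H_{\le k-1}$. By induction on $k$, every element of $\mathcal H_k$ is a limit of polynomials in primitives, with the approximants lying in $\mathcal H_{\le k}$.

The $g$'s form a separable space. So we can choose countably many orthonormal primitives $E_j\in\mathcal H_{k_j}$ whose polynomials approximate every $\Pi_k(K_\ell g)_\ell$. If finitely many suffice, we add unused coordinates at the end of the proof.

*Step 2: primitives are Gaussian.* Write a primitive as $(I_k(h_\ell))_\ell$. For symmetric tensors $u,w$ of orders $j$ and $k-j$,
$$\mathbb E\,I_k(h)I_j(u)I_{k-j}(w)=k!\,\langle h,u\otimes w\rangle .$$
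Taking top singular vectors shows that each matrix flattening of $h_\ell$ has operator norm tending to zero along $\mathcal U$. The contraction norm $\|h_\ell\otimes_jh_\ell\|$ is at most that operator norm times $\|h_\ell\|$. So primitives are asymptotically normal.

For $F,F'$ in the $k$th chaos, $\mathbb EF(X^a)F'(X^b)=(R_\ell)_{ab}^k\,\mathbb EFF'$. Different orders are uncorrelated. Consequently, along $\mathcal U$,
$$\big(E_{j,\ell}(X^a)\big)_{j,a}\Rightarrow(G^a_j)_{j,a},\tag{S2}$$
with convergence of all moments.

*Step 3: the limit kernel.* By (S2), the map $\varphi\mapsto\varphi(E_1,E_2,\dots)$ on polynomials extends to an isometry $\iota:L^2(\gamma)\to\mathcal H$. The projection of $(K_\ell g)_\ell$ onto the closure of $\bigoplus_k\mathcal H_k$ equals $\iota\psi_g$ for some $\psi_g\in L^2(\gamma)$.

If $g\ge0$, then for every polynomial $\varphi$,
$$\int\psi_g\,\varphi^2\,d\gamma=\lim_{\mathcal U}\mathbb E\big[K_\ell g\cdot\varphi(E_\ell)^2\big]\ge0 .$$
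Polynomials are dense in $L^4(\gamma)$, so $\psi_g\ge0$. The map $g\mapsto\psi_g$ is thus linear and positive, and it sends 1 to 1. By the Riesz theorem, applied on a countable dense subspace, $\psi_g=Kg$ for a kernel $K$.

*Step 4: the noise operator.* For $0<s<1$, let $O_s$ be the Ornstein–Uhlenbeck operator with correlation $s$. On $\mathcal H$ we have $O_s=\sum_ks^k\Pi_k$, because the part beyond order $k$ has norm at most $s^k$, uniformly in $\ell$.

Let $\tilde O_s$ act on $L^2(\gamma)$ with correlation $s^{k_j}$ in coordinate $j$. By (S2) with $r=2$,
$$\langle\iota\varphi,O_s\iota\varphi'\rangle=\langle\varphi,\tilde O_s\varphi'\rangle .$$
Expanding $\|O_s\iota\varphi-\iota\tilde O_s\varphi\|^2$ and using $O_s^2=O_{s^2}$ shows that this norm is zero. Hence
$$O_s(K_\ell g)_\ell=\iota\,\tilde O_sKg .\tag{S3}$$

*Step 5: joint expectations.* Choose $s<1$ such that $R'=(R-(1-s^2)I)/s^2$ is positive definite. For large $\ell$, write $X^a=sX'^a+\sqrt{1-s^2}\,N^a$, with the $N^a$ independent standard Gaussian vectors. The correlation matrices of the $X'^a$ tend to $R'$. Then
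$$\mathbb E\prod_aK_\ell g_a(X^a)=\mathbb E\prod_aO_sK_\ell g_a(X'^a).$$

Approximate each $\tilde O_sKg_a$ in $L^2(\gamma)$ by a polynomial, and clip that polynomial to $[-1,1]$. By (S3) and (S2), the limit of the last display is $\mathbb E\prod_a\tilde O_sKg_a(G'^a)$, where the $G'^a$ have overlap matrix $R'$. Since $s^{2k}(R'_{ab})^k=R_{ab}^k$ for $a\ne b$, this equals $\mathbb E\prod_aKg_a(G^a)$. ∎

**Conclusion.** Lemmas 2 and 3 give $\Psi=\mathbb E\prod_aKg_a(G^a)$ for every test. The case $r=1$ and tightness show that $K(x,\cdot)$ is supported on $\mathbb R$ for almost every $x$. By the quantile transform, there is an $f$ such that $f(x,U)$ has law $K(x,\cdot)$. This proves (S1) and Theorem 1. ∎

## S2 The corrected histogram (proof of Theorem 3)

**The increments are estimable.** Fix $l$ and put $t=t_l$. Draw two independent uniform pairs of subsamples, each with overlap $\lceil tm\rceil$. Each of the four sets has limiting private fraction $(1-t)(1-\pi(2-t))>0$, and all four cross overlaps tend to $\pi$.

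By (1) and additivity, the two differences $T(S)-T(S')$ are asymptotically independent. Indeed, the covariance of their Gaussian parts is $C(\pi)-C(\pi)-C(\pi)+C(\pi)=0$.

A second moment computation now shows that the conditional law of $T(S)-T(S')$, given the data, converges weakly in probability to its unconditional limit. Uniformly on $[0,1]$, in probability,
$$\hat h_l(u)\to|\hat\nu(u)|^2\exp\big\{-u^2[C(1)-C(t_l)]\big\},$$
where $\hat\nu$ is the characteristic function of $\nu$. It follows that $\hat u$ is bounded away from zero in probability, and that
$$\hat\Delta_l\to C(t_l)-C(\pi),\qquad 0\le\hat\Delta_l\le\hat u^{-2}\log2 .$$

**The extrapolation is consistent.** Pass to a subsequence on which these statements hold almost surely for all $l$. By dominated convergence, the least squares criterion tends to zero at the degree-$D_n$ truncation of $C$. It therefore tends to zero at $\hat C$, and
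$$\hat C(t_l)-\hat C(\pi)\to C(t_l)-C(\pi)\quad\text{for every }l.$$

Since the coefficients are nonnegative, $\hat C(\pi)\le(\pi/t_1)\hat C(t_1)$. So $\hat C(t_1)$ is bounded, and the polynomials $\hat C$ are uniformly bounded on the complex disk $|z|<t_1$.

By Montel's theorem they have locally uniform subsequential limits. Any such limit differs from $C$ by a constant at the points $t_l$, $l\ge2$, which accumulate at $\pi<t_1$. It therefore differs from $C$ by a constant on the whole disk. Both vanish at 0, so they are equal. Thus $\hat C(\pi)\to C(\pi)$.

**Conclusion.** By (2) and (3), $\hat J_n\Rightarrow J(\cdot-Y)$ as random measures, which gives consistency. If $c\ne0$, then $J$ has a positive density and $C(\pi)>0$. The median is then continuous at $J(\cdot-Y)$, so $a_n(\bar\theta_n-\theta_n)\Rightarrow Y$. The coverage statement follows. ∎

## S3 The dichotomy (proof of Theorem 2)

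### S3.1 A rigidity lemma

**Lemma 4.** *Let $K$ be a kernel from $\mathbb R^d$ to $\mathbb R$. Let $A$ and $B$ be $d\times d$ matrices with $B$ invertible, and put $\mu_x=\mathbb EK(Ax+B\zeta,\cdot)$ with $\zeta\sim\mathcal N(0,I_d)$. If almost all the $\mu_x$ are translates of one law, then there is a vector $b$ such that $\mu_x=\mu_0(\cdot-\langle b,x\rangle)$ for all $x$.*

*Proof.* The map $x\mapsto\mu_x$ is continuous. Hence $\mu_x=\mu_0(\cdot-\sigma(x))$ for all $x$, with $\sigma$ continuous.

Choose $u\ne0$ with $\hat\mu_0(u)\ne0$. Along any line $x+se$, set
$$F(s)=\hat\mu_{x+se}(u)/\hat\mu_0(u)=e^{iu\sigma(x+se)} .$$
This is a Gaussian smoothing of a bounded function. So $F'$ is bounded on $\mathbb R$, and $F$ extends to an entire function with $|F(z)|\le c_1e^{c_2|z|^2}$.

The identity $F(z)\overline{F(\bar z)}=1$ holds on the real line, hence everywhere, so $F$ has no zeros. By Hadamard's theorem, $F=e^Q$ for a polynomial $Q$ of degree at most two. On $\mathbb R$ we have $|F'|=|Q'|$, so $Q$ is affine. Thus $\sigma$ is affine on every line, and $\sigma(0)=0$. ∎

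For a finitely supported sequence $h$, let $J^h$ be the law of $f(G+h,U)$. Consider the property
$$J^h\text{ is a translate of }J\text{ for every finitely supported }h.\tag{S4}$$

### S3.2 Stabilization implies (S4)

Apply stabilization and (2) to two independent data sets. This shows that $L_\xi$ is almost surely a translate of one fixed law.

Fix $d$, condition on $\xi_{>d}$, and apply Lemma 4 to the first $d$ coordinates. For almost every $\xi_{>d}$ there is $b^{(d)}(\xi_{>d})\in\mathbb R^d$ such that
$$L_{\xi+h}=L_\xi\big(\cdot-\langle b^{(d)},h\rangle\big)\qquad\text{for all }h\in\mathbb R^d .$$

The $j$th coordinate of $b^{(d)}$ is the displacement from $L_\xi$ to $L_{\xi+e_j}$. For every $d\ge j$, this displacement is almost surely a function of $\xi_{>d}$. By Kolmogorov's zero–one law it is a constant $b_j$. Therefore
$$J^h=\mathbb EL_{\xi+\Lambda^{-1}h}=J\big(\cdot-\langle b,\Lambda^{-1}h\rangle\big).$$

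### S3.3 Property (S4) implies additivity

Apply Lemma 4, with $A=B=I$, to the conditional law of $f(G,U)$ given $G_{\le d}$. It gives a single sequence $c$ such that $J^h=J(\cdot-\langle c,h\rangle)$ for all finitely supported $h$.

Gaussian convolution is injective on bounded functions. Hence, for each $u$,
$$\mathbb E\big[e^{iuf(G,U)}\mid G_{\le d}\big]=\hat J(u)\exp\Big(iu\sum_{j\le d}c_jG_j+\frac{u^2}2\sum_{j\le d}c_j^2\Big),$$
where $\hat J$ is here the characteristic function of $J$. The left side has modulus at most 1. Taking $u\neq0$ with $\hat J(u)\ne0$ shows that $c\in\ell^2$.

Now let $d\to\infty$. By martingale convergence, the conditional characteristic function of $f(G,U)-\langle c,G\rangle$ given $G$ is nonrandom. This is additivity.

Conversely, additivity implies stabilization by (3). So statements 1 and 2 are equivalent.

### S3.4 Additivity implies estimability

Consider a problem satisfying (N) whose table is contiguous to that of a problem with the given additive limit. For the latter, $d(L_n,L)\to0$ in probability for a fixed law $L$. By contiguity, the same holds for the former.

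By Theorem 1 and the equivalence just proved, the former has additive limits along subsequences. Theorem 3 shows that $\hat J_n$ is consistent for it.

### S3.5 A non-additive limit is not estimable

By Section S3.3, there is a finitely supported $h$ with $d(J^h,J)>0$.

Choose bounded Lipschitz functions $f_n(x_1,\dots,x_{d_n},u)$ converging to $f$ in Gaussian measure, and an integer $k_0=k_{0,n}\to\infty$. Let $d_n$, $k_0$ and $\operatorname{Lip}(f_n)$ grow slowly enough that
$$\big(1+\operatorname{Lip}(f_n)\big)\sum_{j=0}^{d_n}\sqrt{k_j\log n/n}\to0 .$$

**The construction.** Under $P_n$, an observation consists of a uniform label in $[n^3]$ and independent standard normal variables $Y_{j,A}$. These are indexed by $0\le j\le d_n$ and by the $k_j$-subsets $A$ of $[n^3]$.

For a set $I$ of $k_j$ observations with distinct labels, let $A(I)$ be its set of labels and define
$$H_{j,I}=k_j^{-1/2}\sum_{i\in I}Y^{(i)}_{j,A(I)} .$$
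If labels repeat, put $H_{j,I}=0$. Set
$$G_j(S)=\binom m{k_j}^{-1/2}\sum_{I\subset S}H_{j,I},\qquad T(S)=f_n\big(G_1(S),\dots,G_{d_n}(S),G_0(S)\big),$$
with $a_n=1$ and $\theta_n=0$.

Among any $O(n)$ observations, the labels are distinct with probability tending to one. Given distinct labels, the $H_{j,I}$ are i.i.d. standard normal. The fields $G_j$ are then independent and Gaussian, with
$$\operatorname{Cov}\big(G_j(S),G_j(S')\big)=\binom{|S\cap S'|}{k_j}\Big/\binom m{k_j}.$$
For admissible families this tends to $R_{ab}^{k_j}$ when $j\ge1$. It tends to 0 when $j=0$ and $a\ne b$. So the problem has resampling limit $(f,k)$.

Replacing one observation changes $G_j$ by a centered normal variable of variance $2k_j/m$. The growth condition therefore gives (N).

**The alternative.** Under $P_n'$, give each $Y_{j,A}$ with $j\ge1$ the mean $h_j\big[k_j\binom m{k_j}\big]^{-1/2}$. Each $G_j(S)$ is then shifted by $h_j$. Condition (N) still holds, and the sampling law tends to $J^h$.

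The table is a function of the array $(H_{j,I})_{j,\,I\subset[n]}$. The mean of this array is shifted by a vector with squared norm
$$\sum_jh_j^2\binom n{k_j}\Big/\binom m{k_j}\to\sum_jh_j^2\pi^{-k_j}<\infty .$$
So the two tables are mutually contiguous. A method consistent under $P_n$ converges to the shape of $J$ under $P_n'$ as well, and is therefore inconsistent there. ∎

The statistic can be extended by the same sums to other sample sizes, or to samples with repeats. Its values are then still functions of the array $H$, so such evaluations do not help either.

## S4 Regression (proofs of Theorems 4 and 5)

### S4.1 From overlaps to additive limits

The following is a version of the projection argument of Diaconis and Freedman (1984).

**Lemma 5.** *Let $b(S)\in\mathbb R^p$ be a symmetric statistic, with $p\to\infty$, $\mathbb Eb=0$ and $\mathbb E\|b\|^2$ bounded. Suppose that for all sequences of $m$-sets $S,S'$, equal or not,*
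$$\langle b(S),b(S')\rangle-\mathbb E\langle b(S),b(S')\rangle\to0\quad\text{in probability.}\tag{S5}$$
*Let $V_k$ be the second moment of the order-$k$ Hoeffding component of $b$. Take a subsequence along which $V_k\to w_k$ for all $k$ and $\mathbb E\|b\|^2\to\sigma^2$.*

*Let $e$ be uniform on the unit sphere and independent of the data. Then $\sqrt p\langle e,b(S)\rangle$ satisfies (1) with the additive limit*
$$C(t)=\sum_kw_kt^k,\qquad \nu=\mathcal N\big(0,\sigma^2-C(1)\big).$$

*Proof.* We have
$$\mathbb E\langle b(S),b(S')\rangle=\sum_kV_k\binom{|S\cap S'|}k\Big/\binom mk .$$
The $k$th ratio is at most $(|S\cap S'|/m)^k$. So the sum tends to $C(t)$ when $|S\cap S'|/m\to t<1$.

Up to a factor tending to one, $\sqrt p\,e$ is a standard Gaussian vector. Given the data, the projections on that vector are jointly normal, with covariance equal to the Gram matrix of the $b(S_a)$. By (S5), this matrix converges to the required limit. ∎

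**Lemma 6.** *Under the moment conditions of Theorem 5, the estimator (4) has $\mathbb E\|\hat\beta\|^2=O(1)$. Moreover, uniformly in $S$ and $S'$,*
$$\mathbb E\big|\langle\hat\beta(S),\hat\beta(S')\rangle-\mathbb E\langle\hat\beta(S),\hat\beta(S')\rangle\big|=O(m^{-1/4}).$$

*Proof.* Subtract $\ell(y,0)$ from the loss, and write $F_S$ for the objective in (4). For $0\le\eta\le\tau/2$, let
$$\Phi(\eta)=\min_{b,b'}\ F_S(b)+F_{S'}(b')+\eta\langle b,b'\rangle .$$
This objective is $\tau/2$-strongly convex. It has a subgradient at the origin with bounded second moment, because
$$\mathbb E\Big\|\frac1m\sum_{i\in S}\ell'(y_i,0)X_i\Big\|^2\le\|\mathbb EX_1X_1'\|_{op}+\frac{\mathbb E\|X_1\|^2}m .$$
So its minimizer has bounded second moment. The same holds for the minimizer $(b_{-i},b'_{-i})$ obtained by deleting observation $i$. Let $\Phi_{-i}$ be the corresponding minimum.

The deleted terms are jointly $\sqrt2\|X_i\|/m$-Lipschitz. Strong convexity gives
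$$|\Phi-\Phi_{-i}|\le\frac{|X_i'b_{-i}|+|X_i'b'_{-i}|}m+\frac{2\|X_i\|^2}{\tau m^2}.$$
Since $X_i$ is independent of $(b_{-i},b'_{-i})$, the right side has second moment $O(m^{-2})$. The Efron–Stein inequality yields $\operatorname{Var}\Phi(\eta)=O(1/m)$.

Strong convexity also gives
$$0\le\Phi(0)+\eta\langle\hat\beta(S),\hat\beta(S')\rangle-\Phi(\eta)\le\frac{\eta^2}\tau\big(\|\hat\beta(S)\|^2+\|\hat\beta(S')\|^2\big).$$
Divide by $\eta$ and take $\eta=m^{-1/4}$. ∎

### S4.2 Proof of Theorem 5

For $S''$ disjoint from $S$,
$$\langle\hat\beta(S),\mathbb E\hat\beta\rangle=\mathbb E\big[\langle\hat\beta(S),\hat\beta(S'')\rangle\mid Z_i,\ i\in S\big].$$
So Lemma 6 implies (S5) for $b=\hat\beta-\mathbb E\hat\beta$.

Let $\Psi_{n,j}(v)$ be the value of the $j$th test for $T=\sqrt p\langle v,b\rangle$. Apply Lemma 5 to two disjoint copies of the family defining this test. Since $C(0)=0$, the two copies are asymptotically independent. This holds along a further subsequence of any subsequence, so $\operatorname{Var}\Psi_{n,j}(e)\to0$.

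By Markov's inequality, for some $\varepsilon_n\to0$ the sets
$$\mathcal V_n=\Big\{v:\ \sum_j2^{-j}\big|\Psi_{n,j}(v)-\mathbb E\Psi_{n,j}(e)\big|\le\varepsilon_n\Big\}$$
have measure tending to one. For $v\in\mathcal V_n$, criterion (S1) holds along the subsequences of Lemma 5, with an additive limit. Theorem 3 completes the proof. ∎

### S4.3 Proof of Theorem 4

Rescale $\rho$ to be 1-Lipschitz, with $\rho(0)=0$. Put $\kappa'=\kappa/\pi<1$ and
$$\ell_i(t)=\rho(\epsilon_i-\lambda_it)-\rho(\epsilon_i).$$
The vector $b(S)=\Sigma^{1/2}(\hat\beta(S)-\beta)$ minimizes
$$\mathcal L(b)=\frac1m\sum_{i\in S}\ell_i(\Gamma_i'b).$$
We show that it is close to a ridge-penalized minimizer, to which Lemma 6 applies. The Hilbert space formulation in Step 1 follows Bellec and Koriyama (2023).

**Step 1: a scalar problem.** Let $\ell$ be a generic copy of $\ell_i$, with unique minimizer $t_*=\epsilon/\lambda$. Let $N\sim\mathcal N(0,1)$ be independent of it. For $r\ge0$, define
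$$\varphi(r)=\min\big\{\mathbb E\ell(rN+V):\ \|V\|_2\le r\sqrt{\kappa'}\big\},$$
over square integrable functions $V$ of $(\epsilon,\lambda,N)$. The minimum is attained by weak compactness. The function $\varphi$ is convex and Lipschitz, and $\varphi(0)=0$. We claim that it has a unique minimizer $r_*$, with $r_*>0$ and $\varphi(r_*)<0$.

*Negativity.* Since $\epsilon$ has no atoms, $\ell'(0)$ exists and is nonzero almost surely. Taking $V=-r\sqrt{\kappa'}\,\ell'(0)/\|\ell'(0)\|_2$ shows that $\varphi(r)<0$ for small $r>0$.

*Coercivity.* We have $\rho(x)\ge c_1|x|-c_2$ with $0<c_1\le1$. Splitting according to whether $|\epsilon|\le M$ gives
$$\liminf_{r\to\infty}\frac{\varphi(r)}r\ge c_1\min_{\|W\|_2\le\sqrt{\kappa'}}\mathbb E|\lambda(N+W)|-4\|\lambda1_{|\epsilon|>M}\|_2 .$$
The minimum is attained, and it is positive because $\kappa'<1$ excludes $W=-N$. So the right side is positive for large $M$.

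*The constraint binds.* An unconstrained minimizer must satisfy $V=t_*-rN$. This has norm at least $r$, so it is infeasible for $r>0$. Hence the constraint is active at every optimal $V$, with a positive Lagrange multiplier.

*Uniqueness.* Suppose that $0<r_1<r_2$ both minimize $\varphi$, with optimal $V_1$ and $V_2$. Their midpoint is optimal too, so its constraint is active. Equality in the triangle inequality forces $V_i=r_iW$ for a common $W$.

The map $r\mapsto\mathbb E\ell(r(N+W))$ is constant on $[r_1,r_2]$. So its convex integrand is almost surely affine there. The first-order condition at the midpoint therefore extends to both endpoints. For some $\mu>0$,
$$-\mu W\in\partial\ell\big(r_i(N+W)\big),\qquad i=1,2.$$

Given $\ell$, $r$ and $N$, this relation has a unique solution $w_r(N)$, which is continuous in $N$. For almost every $\ell$, the functions $w_{r_1}$ and $w_{r_2}$ agree almost everywhere, hence everywhere. But $w_r(N)=0$ exactly when $rN=t_*$. This forces $t_*=0$ almost surely, a contradiction.

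**Step 2: Gaussian comparison.** We use the convex Gaussian min–max theorem (Thrampoulidis, Oymak and Hassibi, 2015). For compact constraint sets and continuous $\psi$, put
$$A=\min_b\max_u\ u'\Gamma b+\psi(b,u),\qquad A'=\min_b\max_u\ \|b\|\,g'u+\|u\|\,h'b+\psi(b,u),$$
where $\Gamma$, $g$ and $h$ have independent standard normal entries. Then $\mathbb P(A<x)\le2\,\mathbb P(A'\le x)$. If the sets are convex and $\psi$ is convex–concave, then also $\mathbb P(A>x)\le2\,\mathbb P(A'\ge x)$.

Condition on the $\ell_i$ and take $\psi=-\sum_i\ell_i^*(u_i)$, where $\ell_i^*$ is the convex conjugate. If a conjugate is infinite at an endpoint of its domain, exhaust that domain by compact intervals and use Dini's theorem.

On the sphere $\|b\|=r$, the minimizing direction in $A'$ is $-h/\|h\|$. By minimax duality, $A'/m$ on that sphere equals
$$\varphi_m(r)=\min\Big\{\frac1m\sum_i\ell_i(rg_i+V_i):\ \sum_iV_i^2\le r^2\|h\|^2\Big\}.$$

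For $r>0$, Lagrange duality gives
$$\varphi(r)=\sup_{\mu>0}\Big\{\mathbb E\min_t\big[\ell(rN+t)+\mu t^2/2\big]-\mu\kappa'r^2/2\Big\}.$$
The same formula holds for $\varphi_m$, with an empirical mean in place of $\mathbb E$ and $\|h\|^2/m$ in place of $\kappa'$. The functions in braces are concave in $\mu$, and they converge pointwise in probability by the law of large numbers.

The limiting function tends to $-\infty$ as $\mu\to\infty$. As $\mu\to0$ it tends to the unconstrained infimum, which is below $\varphi(r)$ by Step 1. Concavity then gives $\varphi_m(r)\to\varphi(r)$ in probability. The convergence is locally uniform in $r$, since the Lipschitz constants are $O_P(1)$.

Applying the comparison on balls and spheres, we get $\min\mathcal L\to\varphi(r_*)$ in probability. Moreover, for each $\delta>0$ there is $c_\delta>0$ such that, with probability tending to one,
$$\mathcal L(b)\ge\varphi(r_*)+c_\delta\quad\text{whenever }\big|\,\|b\|-r_*\big|\ge\delta .\tag{S6}$$
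Convexity extends this bound from the sphere of radius $r_*+\delta$ to its exterior. In particular, $\|b(S)\|\to r_*$ in probability.

**Step 3: overlaps concentrate.** Let $b_\tau$ minimize $\mathcal L(b)+\tau\|b\|^2/2$, and write $b=b(S)$. Then
$$\mathcal L(b_\tau)\le\mathcal L(b)+\tau\|b\|^2/2 .$$
By (S6), for $\tau$ small we have $\|b_\tau\|\ge r_*-\delta$ with probability tending to one. Strong convexity and $\mathcal L(b)\le\mathcal L(b_\tau)$ give
$$\|b-b_\tau\|^2\le\|b\|^2-\|b_\tau\|^2 .$$
So $b_\tau$ approximates $b$ in probability, as $n\to\infty$ and then $\tau\to0$.

Lemma 6 applies to $b_\tau$, with covariates $\lambda_i\Gamma_i$. It follows that the bounded statistic $\bar b=b\,1_{\|b\|\le r_*+1}$ satisfies (S5). It has mean zero by rotational invariance, and it equals $b$ with probability tending to one.

**Step 4: the Gaussian part is nonzero.** Put
$$s=-\frac1m\sum_{i\in S}\ell_i'(0)\,\Gamma_i .$$
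This is a centered sum of independent terms, with $\mathbb E\|s\|^2=O(1)$. By convexity, $\langle s,b\rangle\ge-\min\mathcal L\ge0$. Hence
$$\liminf_n\mathbb E\langle s,\bar b\rangle\ge-\varphi(r_*)>0 .$$
Only the first Hoeffding component of $\bar b$ contributes to this expectation. Therefore $\liminf_nV_1>0$.

**Conclusion.** Rotate all the $\Gamma_i$ by a common Haar orthogonal matrix. This shows that the process
$$T(S)=\sqrt p\,v'\big(\hat\beta(S)-\beta\big)$$
has the same law as $(v'\Sigma^{-1}v)^{1/2}\sqrt p\,\langle e,b(S)\rangle$.

By Lemma 5, every subsequence has a further subsequence with an additive limit. In that limit $J$ is centered normal and, by Step 4, $c\ne0$. Theorem 3 gives all the assertions. ∎
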